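\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\bA{\mathbb{A}}
\def\bC{\mathbb{C}}
\def\bF{\mathbb{F}}
\def\bP{\mathbb{P}}
\def\bQ{\mathbb{Q}}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\fg{\mathfrak{g}}
\def\ft{\mathfrak{t}}
\def\cD{\mathcal{D}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\hH{\widehat{H}}
\def\p{\partial}
\def\ev{\operatorname{ev}}
\def\Inv{\operatorname{Inv}}
\def\Res{\operatorname*{Res}}

\title[Quantum cohomology of Kac--Moody flag manifolds]
{Quantum cohomology of Kac--Moody flag manifolds and a mirror theorem for their Toda lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
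Let $X$ be the flag manifold of a symmetrizable Kac--Moody group. We show that the space of stable rational curves of degree $d$ through a point of $X$ is compact exactly when $d$ dominates no positive imaginary coroot. Counting curves then gives an associative product on $H^*(X;\bZ)\otimes K$, where $K$ is $\bZ[q_1,\ldots,q_n]$ modulo the monomials of the imaginary coroots. For loop groups, we prove that the conjectured product over the whole polynomial ring does not exist. Equivariantly, curves of all degrees can be counted, with poles only along the imaginary cone. Our main result is that the Toda lattice of every symmetrizable Kac--Moody algebra arises from these invariants, in the manner of Givental and Kim, after a mirror transformation. This transformation is trivial precisely in finite and affine type.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be the Kac--Moody group of an indecomposable symmetrizable generalized Cartan matrix $A$ of size $n$, with Lie algebra $\fg$, maximal torus $T$ and Weyl group $W$. The simple roots $\alpha_i\in\ft^*$ are linearly independent, as are the simple coroots $\alpha_i^\vee\in\ft$. We choose fundamental weights $\omega_i$ and a nondegenerate $W$-invariant rational form $(\ ,\ )$ on $\ft$ with $r_i:=\frac12(\alpha_i^\vee,\alpha_i^\vee)>0$.

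By the flag manifold of $G$ we mean Kashiwara's scheme $X$ \cite{Kas}. Its $T$-fixed points are the elements of $W$. Each $w\in W$ gives a projective Schubert variety $X_w$ of dimension $\ell(w)$ and an opposite one $X^w$ of codimension $\ell(w)$. The classes $\sigma_w:=[X^w]$ are the basis of $H^*(X;\bZ)$ dual to the $[X_w]$, and we write $\sigma_i:=\sigma_{s_i}$. A curve has degree $d=\sum d_i\alpha_i^\vee$ if the line bundle $\cL_\lambda$ attached to a weight $\lambda$ has degree $\lambda(d)$ on it. We put $|d|:=\sum d_i$ and $q^d:=\prod q_i^{d_i}$, and we order degrees coordinatewise.

If $A$ is of finite type, the quantum cohomology of $X$ is described by the open Toda lattice \cite{Gi-Ki,Ki}. Guest and Otofuji \cite{Gu-Ot} and Mare \cite{Ma1} showed that the periodic Toda lattice would play this role for loop groups, provided that a quantum product with the usual properties exists. Mare \cite{Ma2} constructed a finite dimensional substitute over the ring $\bZ[q_1,\ldots,q_n]/(q_1\cdots q_n)$. He left open both the existence of the product and its definition by stable curves. A Toda Hamiltonian can be written down for every $A$, so two questions make sense in general. Can the rational curves in $X$ be counted? If so, does the count produce the Toda lattice of $A$? We answer both, and the answers are governed by the imaginary roots.

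Denote by $\cM_{m,d}(w)$ the stack of genus zero stable maps $f:(C,p_0,\ldots,p_m)\to X$ of degree $d$ with $f(p_0)=w$. Call $d\ge0$ {\it definite} if $(d',d')>0$ whenever $0<d'\le d$. Equivalently, $d$ dominates no positive imaginary coroot (Section \ref{construction}). The monomials of definite degree are a basis of
$$K:=\bZ[q_1,\ldots,q_n]/(q^\gamma\mid \gamma \text{ a positive imaginary coroot}).$$
For the loop group of $SL_n$ this is the coefficient ring of \cite{Ma2}.

\begin{theorem}\label{count}
{\rm (a)} For $d>0$, $\cM_{m,d}(w)$ is a smooth separated Deligne--Mumford stack of finite type and of dimension $2|d|+m-2$. It is proper if and only if $d$ is definite.

{\rm (b)} There is a product $\star$ on $H^*(X;\bZ)\otimes K$ such that:
\begin{itemize}
\item[(i)] it is bilinear over the coefficient ring, and graded for $\deg q_i=4$;
\item[(ii)] it reduces to the cup product at $q=0$;
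\item[(iii)] it is commutative and associative;
\item[(iv)] the coefficients of $q^d$ satisfy $d_i(\sigma_j\star\phi)_d=d_j(\sigma_i\star\phi)_d$ for all $i,j$ and $\phi\in H^*(X)$;
\item[(v)] $\sum_{i,j}(\alpha_i^\vee,\alpha_j^\vee)\,\sigma_i\star\sigma_j=2\sum_ir_iq_i$;
\item[(vi)] if $d$ is definite and $\ell(u)+\ell(v)=\ell(w)+2|d|$, the coefficient of $q^d\sigma_w$ in $\sigma_u\star\sigma_v$ is the number of maps $\bP^1\to X$ of degree $d$ which send $0$ into $X_w$ and $1,\infty$ into general translates of $X^u,X^v$;
\item[(vii)] $\sigma_i\star\sigma_u=\sigma_i\sigma_u+\sum_\beta\omega_i(\beta^\vee)q^{\beta^\vee}\sigma_{us_\beta}$, where $\beta$ runs over the positive real roots with $\ell(us_\beta)=\ell(u)+1-2|\beta^\vee|$.
\end{itemize}
\end{theorem}

Property (iv) comes from the divisor axiom, and (v) is the Toda relation. For loop groups the passage to $K$ cannot be avoided. This gives a negative answer to the existence question above.

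\begin{theorem}\label{nogo}
If $A$ is of affine type, no product on $H^*(X;\bR)\otimes\bR[q_1,\ldots,q_n]$ has the properties {\rm (i)--(v)}.
\end{theorem}

The remaining degrees can be reached equivariantly. We view $S:=H_T^*({\rm pt};\bQ)$ as the ring of polynomials in $a\in\ft$, with fraction field $\bF$. The {\it weight} of a $T$-line is its Euler class, with the sign chosen so that the tangent weights of $X$ at $w$ are the $w\eta$, for $\eta$ a positive root. Restriction to fixed points embeds $H_T^*(X)$ in the ring $\cH$ of all functions $W\to\bF$. The class $x_\lambda:=c_1(\cL_\lambda)$ becomes the function $w\mapsto w\lambda$. Every $\phi\in\cH$ is uniquely a possibly infinite sum $\sum c_w\sigma_w$, and $c_w=\int_{X_w}\phi$ is a linear combination of finitely many values of $\phi$ \cite[Ch.~11]{Ku}.

Let $Z$ be the {\it imaginary cone}, that is, the set of nonzero $\chi$ in the root lattice with $w\chi\ge0$ for all $w\in W$. It contains the positive imaginary roots. Set
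$$R:=S[\chi^{-1}\mid\chi\in Z],\qquad \hH:=\prod_{w\in W}R\sigma_w\subset\cH .$$
With $\psi$ the cotangent class at $p_0$, define an element of $\cH$ by the localized integrals
$$\langle\psi^k;\phi_1,\ldots,\phi_m\rangle_d(w):=\int_{\cM_{m,d}(w)}\psi^k\,\ev_1^*\phi_1\cdots\ev_m^*\phi_m .$$
For $\tau\in\hH[[q]]$ without constant term, we put
\begin{align*}
\phi\star_\tau\phi'&:=\sum_{d,m}\frac{q^d}{m!}\langle1;\phi,\phi',\tau,\ldots,\tau\rangle_d,\\
L_\tau\phi&:=\phi+\sum_{(d,m)\ne(0,0)}\frac{q^d}{m!}\Big\langle\frac1{\hbar-\psi};\phi,\tau,\ldots,\tau\Big\rangle_d,
\end{align*}
where $\tau$ is inserted $m$ times. The small quantum product is $\star_0$, and the small $J$-function is $J:=L_01$. Finally, let $\p_\lambda q^d:=\lambda(d)q^d$ and
$$\tilde x_\lambda:=x_\lambda+\p_\lambda\tau,\qquad \nabla_\lambda:=\hbar\p_\lambda+\tilde x_\lambda\star_\tau .$$

\begin{theorem}\label{equiv}
If $\phi_1,\ldots,\phi_m\in\hH$, then $\langle\psi^k;\phi_1,\ldots,\phi_m\rangle_d\in\hH$. The product $\star_\tau$ on $\hH[[q]]$ is commutative and associative with unit $1$, and
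\begin{equation}\label{qde}
(\hbar\p_\lambda+x_\lambda)L_\tau=L_\tau\nabla_\lambda .
\end{equation}
In particular, the Dubrovin connection $\nabla$ is flat.
\end{theorem}

The Toda lattice of $A$ has Hamiltonian $\frac12(p,p)-\sum r_iq_i$. The formal eigenfunction of its quantization is the {\it Whittaker series} $I=\sum_{d\ge0}I_d(a,\hbar)q^d$, defined by $I_0=1$ and
\begin{equation}\label{whit}
\Big(\hbar(a,d)+\frac{\hbar^2}2(d,d)\Big)I_d=\sum_{i=1}^nr_iI_{d-\alpha_i^\vee}.
\end{equation}
We regard $I_d$ as the function $w\mapsto I_d(w^{-1}a,\hbar)$ on $W$. Let $(\lambda_j)$ and $(\lambda^j)$ be dual bases of $\ft^*$. Our principal result is the following mirror theorem.

\begin{theorem}\label{mirror}
There are unique $\tau\in\hH[[q]]$ and $\Upsilon\in\hH[[\hbar]][[q]]$, equal to $0$ and $1$ at $q=0$, such that
$$I=L_\tau\Upsilon$$
when the coefficients are expanded at $\hbar=0$. They have the following properties.
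\begin{itemize}
\item[(i)] $\big(\frac12\sum_j\nabla_{\lambda_j}\nabla_{\lambda^j}-\sum_ir_iq_i\big)\Upsilon=\frac12(a,a)\Upsilon$.
\item[(ii)] $\frac12\sum_j\tilde x_{\lambda_j}\star_\tau\tilde x_{\lambda^j}-\sum_ir_iq_i=\frac12(a,a)$.
\item[(iii)] $\tau\equiv0$ and $\Upsilon\equiv1$ modulo the monomials $q^\gamma$ with $(\gamma,\gamma)<0$.
\item[(iv)] The following are equivalent: $A$ is of finite or affine type; $\tau=0$; the small product satisfies the Givental--Kim relation
\begin{equation}\label{gk}
\frac12\sum_jx_{\lambda_j}\star_0x_{\lambda^j}-\sum_ir_iq_i=\frac12(a,a).
\end{equation}
\end{itemize}
\end{theorem}

The substance of the existence statement is that $\tau$ and $\Upsilon$ lie in $\hH$ and not only in $\cH$: they are cohomology classes with no poles outside the imaginary cone. In indefinite type the Hamiltonian is in general the only relation among the classes $\tilde x_\lambda$.

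\begin{corollary}\label{presentation}
Let $A$ be of indefinite type with $\det A\ne0$, and let $S[p]$ be the ring of polynomials in $(a,p)\in\ft\times\ft$. The kernel of the continuous $S[[q]]$-algebra homomorphism $S[p][[q]]\to(\hH[[q]],\star_\tau)$, $\lambda(p)\mapsto\tilde x_\lambda$, is generated by $\frac12(p,p)-\sum r_iq_i-\frac12(a,a)$.
\end{corollary}

\noindent{\bf Remarks.}
1. In untwisted affine type, the operators in Theorem \ref{count} (vii) were introduced by Mare and Mihalcea \cite{Ma-Mi}. They proved that these operators commute modulo the imaginary coroot, observed that they need not commute beyond it, and obtained a product on the subring generated by divisors. They also lifted the finite dimensional ring of \cite{Ma2} to all degrees and all Lie types. Theorem \ref{count} treats the whole cohomology ring for every $A$, and Theorem \ref{nogo} shows that no other choice of operators can work.

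2. That based rational curves of given degree form finite dimensional spaces goes back to Atiyah \cite{At} for loop groups. For general $A$ it is proved in \cite{Br-Fi-Ga}, by means of a theorem of Joseph. In finite and untwisted affine type, Braverman \cite{Br} expressed $I$ by integrals over zastava and Uhlenbeck spaces. He proposed it as the $J$-function of the affine flag manifold, whose Gromov--Witten theory was not available. Theorem \ref{mirror} agrees with this proposal and shows that its analogue is false in every indefinite type.

3. Comparing two series through their residues in $\hbar$ is Givental's method \cite{Gi}, developed further in \cite{Bro,CCIT}. The new feature here is that $I$ has poles which correspond to no invariant curve. These poles create the mirror map.

Section \ref{spaces} studies the spaces of stable maps, and Section \ref{construction} builds the products from them. We then compute the residues of $I$ and deduce the mirror theorem. Section \ref{obstructions} contains the two negative results, namely non-compactness and Theorem \ref{nogo}. We end with the first term of the mirror map in rank two.

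\section{Spaces of stable maps}\label{spaces}

In this section we reduce the study of curves in $X$ to finite dimensions and locate the directions in which curves can escape. We rely on two facts, from \cite{Kas} and \cite{Kat}.
\begin{itemize}
\item[(X1)] Besides $G$, the pro-unipotent group $U$ with Lie algebra $\prod_{\eta>0}\fg_{-\eta}$ acts on $X$. The orbit of $e\in W$ is an open subscheme $\Omega\simeq U$. The orbits of $U$ are the sets $Uw\subset w\Omega$, and $X^w$ is the closure of $Uw$.
\item[(X2)] Let $\rho:=\sum\omega_i$, and let $\widehat V$ be the product of the weight spaces of the irreducible module with highest weight $\rho$. Then $\cL_\rho$ embeds $X$ equivariantly as a {\it closed} subscheme of $\bP(\widehat V)$, and $w\Omega$ is the locus where the coordinate of weight $w\rho$ is nonzero.
\end{itemize}

For a finite set $\Sigma\subset W$, put $X_\Sigma:=\bigcup_{w\in\Sigma}w\Omega$. Let $U_N\subset U$ correspond to the roots of height at least $N$. For large $N$ it is a subgroup of finite codimension of each $wUw^{-1}$, $w\in\Sigma$. The affine spaces $U_N\backslash w\Omega$ glue to a smooth $T$-variety $Y$, over which $X_\Sigma$ is a $U_N$-torsor (cf. \cite{Kas-Sh}). The bundles $\cL_\lambda$ and the subschemes $X^v\cap X_\Sigma$ descend to $Y$. So do the coordinates of weight $w\rho$, $w\in\Sigma$. Their nonvanishing loci are affine and cover $Y$, so $Y$ is quasi-projective.

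\begin{lemma}\label{lift}
Let $(C,p_0)$ be a family of pointed nodal curves of genus zero, and let $f:C\to Y$. Every lift of $f(p_0)$ to $X_\Sigma$ extends uniquely to a lift of $f$. On each fibre, $H^1(C,f^*TY(-p_0))=0$.
\end{lemma}

\begin{proof}
The sheaf $\cO_C(-p_0)$ has no cohomology along the fibres. Hence a section of a $\mathbb G_a$-torsor over $p_0$ extends uniquely to $C$. The same follows for unipotent groups by induction, and for $U_N$ by passing to the limit.

The algebra $\fg$ is spanned by the Lie algebras of the conjugates of $T$ and of the root subgroups for $\pm\alpha_i$, because this span is an ideal containing the generators. The corresponding vector fields on $X$ generate the pull-back of $TY$: over $w\Omega$, those from $\bigoplus_{\eta>0}\fg_{-w\eta}$ suffice. Since $f$ lifts, $f^*TY$ is a quotient of a trivial bundle, and the vanishing follows.
\end{proof}

Let $\Xi$ be a fixed point or a Schubert variety $X_w$, and let $\cM_{m,d}(\Xi)$ be the stack of stable maps with $f(p_0)\in\Xi$. By Lemma \ref{lift}, it is the increasing union, over large $\Sigma$, of the open substacks
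\begin{equation}\label{model}
\Xi\times_Y\overline M_{0,m+1}(Y,d).
\end{equation}
These are separated Deligne--Mumford stacks with quasi-projective coarse spaces. They are smooth over $\Xi$, and the maps with smooth domain are dense in them (see \cite{Fu-Pa}).

\begin{lemma}\label{limit}
Let $\xi$ be a cocharacter of $T$ which is $W$-conjugate to a dominant one. For every stable map $f$ to $X$, the family $\xi(t)^{-1}f$ has a stable limit in $X$ as $t\to0$.
\end{lemma}

\begin{proof}
We may assume that $\xi$ is dominant. In a weight basis of $\widehat V$, the map $f$ is given by sections $z_0,z_1,\ldots$ in the finite dimensional space $E:=H^0(C,f^*\cL_\rho)$. The family is given by sections $t^{n_j}z_j$ with $n_j\ge0$. These generate a finitely generated submodule of $E\otimes\bC[t]$, so they are all $\bC[t]$-linear combinations of those with $j\le l$, for some $l$. These relations define a closed subscheme $\bP^l\times\bA^1$ of $\bP(\widehat V)\times\bA^1$. By (X2), its intersection with $X\times\bA^1$ is projective over $\bA^1$. It contains the family, so stable reduction applies.
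\end{proof}

Next we describe the $T$-fixed stable maps. The chart $w\Omega$ is a product of root spaces, with linear action of $T$. An irreducible invariant curve through $w$ therefore lies, in this chart, in the root spaces of a single ray. Positive imaginary roots stay positive under $W$, whereas the tangent weights at the two ends of a complete invariant curve are opposite. So if the curve is complete, the ray is real. Thus the complete invariant curves are the lines $C_{w,\beta}$ joining $w$ to $ws_\beta$, for $\beta$ a positive real root. The line $C_{w,\beta}$ has degree $\beta^\vee$ and tangent weight $w\beta$ at $w$.

A fixed stable map is a tree of contracted components and of {\it edges}, that is, covers of such lines branched only at the two ends. As usual \cite{Gr-Pa}, each fixed component of \eqref{model} is a finite quotient of a product of spaces $\overline M_{0,l}$, and so it is proper. Write $\Inv(w):=\{\eta>0\mid w\eta<0\}$. This is a set of $\ell(w)$ real roots with sum $\rho-w^{-1}\rho$. For $\eta\in\Inv(s_\beta)$ we have $\eta(\beta^\vee)\ge1$, and
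\begin{equation}\label{inv}
\sum_{\eta\in\Inv(s_\beta)}\eta(\beta^\vee)=2|\beta^\vee|,\qquad\text{hence}\qquad\ell(s_\beta)\le2|\beta^\vee|-1 .
\end{equation}

The tangent space to $\cM_{m,d}(v)$ at a fixed map is $H^0(C,f^*TY(-p_0))$, plus the deformations and minus the automorphisms of the pointed curve. By Lemma \ref{lift}, the first term is filtered by the spaces $H^0(C',f^*TY(-p'))$, where $C'$ is an edge and $p'$ is its end nearer to $p_0$. Suppose that $C'$ covers $C_{w,\beta}$ with degree $k$ and that $f(p')=w$. The virtual representation $T_wY-T_{ws_\beta}Y$ consists of the weights $w\eta$ minus the weights $ws_\beta\eta$, for $\eta\in\Inv(s_\beta)$. Localization on $C'$ shows that the edge contributes the weights
\begin{equation}\label{edge}
w\Big(\eta-\frac jk\beta\Big),\qquad \eta\in\Inv(s_\beta),\quad1\le j\le k\,\eta(\beta^\vee).
\end{equation}
Automorphisms of $C'$ cancel the single zero weight. They also cancel $-w\beta/k$ if the far end is neither a node nor a marked point. The remaining nonzero weights come from smoothing the nodes. For a node over $w$ which lies on one edge, respectively on two edges, they are
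\begin{equation}\label{node}
w\beta/k,\qquad\text{respectively}\qquad w(\beta/k+\beta'/k').
\end{equation}

\begin{proposition}\label{finite}
The stack $\cM_{m,d}(\Xi)$ equals \eqref{model} for large $\Sigma$. Its dimension is $\dim\Xi+2|d|+m-2$.
\end{proposition}

\begin{proof}
Suppose that $f\in\cM_{m,d}(\Xi)$ meets $Uv$. Take successive limits along regular dominant cocharacters which span $\ft$. Every point of $Uv$ flows to $v$, so we obtain a fixed stable map through $v$. Hence $v$ is joined to a fixed point of $\Xi$ by a chain of lines of total degree at most $d$. This leaves finitely many $v$, and the first claim follows from (X1). Every component contains a fixed point. There $\dim H^0(C,f^*TY(-p_0))=2|d|$ by \eqref{inv} and \eqref{edge}, which gives the dimension.
\end{proof}

\begin{proposition}\label{escape}
Let $M$ be a closed $T$-stable subvariety of the coarse space of $\cM_{m,d}(\Xi)$. If $M$ is not proper, it contains an invariant curve through a fixed point on which $T$ acts by a character proportional to an element of $Z$.
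\end{proposition}

\begin{proof}
We may assume that $M$ is irreducible. Choose a regular dominant $\xi$ with $M^\xi=M^T$, and an equivariant projective completion $\overline M$.

\noindent{\it Claim.} Some $\xi$-orbit in $M$ has a limit outside $M$.

Suppose not. Since $M^\xi$ is proper, it is open and closed in $\overline M{}^\xi$. So every irreducible $\xi$-invariant curve in $\overline M$ lies either in $M$ or in its complement. The closures of general orbits, together with their degenerations, are connected invariant curves which cover $\overline M$. All of them meet the closed set $M^\xi$, because the general ones do. Hence they lie in $M$, and $M=\overline M$. This contradiction proves the claim (compare \cite{Ha-Ro}).

Take a point on such an orbit, and normalize the closure in $M$ of its $T$-orbit. We get a toric variety which is not complete and which has a fixed point, by Lemma \ref{limit}. In its fan, some cone of maximal dimension has a facet shared with no other such cone. This facet gives a closed invariant curve $\bA^1$, on which $T$ acts by a character $\chi\ne0$.

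By Lemma \ref{limit}, $\chi$ does not change sign on the set of all $W$-conjugates of dominant cocharacters. It lies in the span of the roots, since their common kernel acts trivially on $X$. Hence a nonzero multiple of $\chi$ belongs to $Z$.
\end{proof}

\section{Construction of the products}\label{construction}

We treat the equivariant product first and then specialize it.

\medskip
\noindent{\it Proof of Theorem \ref{equiv}.}
Fix $w$ and $d$, and let $\Sigma$ contain every point which is joined to $w$ by a chain of lines of degree at most $d$. By Proposition \ref{finite}, the value at $w$ of a bracket of degree $d$ is the value at $w$ of the localized push-forward along the smooth map $\ev_0:\overline M_{0,m+1}(Y,d)\to Y$. The same $Y$ computes all brackets which arise when such a curve is split at a node.

The stacks $\overline M_{0,m+1}(Y,d)$ are smooth with proper fixed loci. Their forgetful maps are proper and their boundary divisors are fibre products over $Y$. The localized class of the diagonal of $Y$ is $\sum_v[v]\otimes[v]/e(T_vY)$. So the string equation, the divisor equation, the WDVV equation and the topological recursion relation hold for the localized invariants of $Y$, with their usual proofs \cite{Fu-Pa,Gi}. They give the ring axioms and \eqref{qde} at $w$ and in degree $d$, for arbitrary insertions from $\cH$.

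It remains to control the poles. Only finitely many $\sigma_v$ are nonzero on a given $Y$, so we may assume that the $\phi_j$ are Schubert classes. Since $\ev_0$ is smooth, the coefficient of $\sigma_w$ in the bracket is the localized integral
\begin{equation}\label{coeff}
\int_{\cM_{m,d}(X_w)}\psi^k\,\ev_1^*\phi_1\cdots\ev_m^*\phi_m .
\end{equation}
Its denominator is a product of characters. Let $\chi$ be a character which is not proportional to an element of $Z$, and let $T'$ be the identity component of its kernel. The $T'$-fixed locus of $\cM_{m,d}(X_w)$ is proper by Proposition \ref{escape}. By the localization theorem \cite{Bri}, the integrand is pushed forward from this locus once the characters which are nontrivial on $T'$ are inverted. Hence \eqref{coeff} has no pole along $\chi$. It follows that \eqref{coeff} lies in $R$. \hfill$\square$

\medskip
We need two elementary observations. First, every $\chi\in Z$ satisfies $(\chi,\chi)\le0$. Indeed, a conjugate of minimal height is positive and pairs nonpositively with all simple roots.

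Second, let $\gamma>0$ be a minimal degree with $(\gamma,\gamma)\le0$. Its support is connected. Also $\alpha_i(\gamma)\le0$ for all $i$, since otherwise $\gamma-\alpha_i^\vee$ would be a smaller such degree. So $\gamma$ is an imaginary coroot \cite[Theorem 5.4]{Kac}. Conversely, imaginary coroots have nonpositive norm. Thus the two descriptions of definite degrees agree.

\begin{proposition}\label{proper}
If $d$ is definite, then $\cM_{m,d}(\Xi)$ is proper.
\end{proposition}

\begin{proof}
Otherwise Proposition \ref{escape} gives an invariant curve whose character $\chi$ has $(\chi,\chi)\le0$. The invariant curves in $\Xi$ have real roots as weights, so $\ev_0$ contracts our curve to a fixed point $v$. Hence $\chi$ is proportional to a nonzero tangent weight of $\cM_{m,d}(v)$ at a fixed map. We show that all such weights have positive norm. For real roots $\beta,\eta$ and numbers $j,k$ we have
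\begin{equation}\label{norm}
(k\beta^\vee+j\eta^\vee,k\beta^\vee+j\eta^\vee)=\frac{4\,(j\beta+k\eta,j\beta+k\eta)}{(\beta,\beta)(\eta,\eta)} .
\end{equation}
For a node on two edges we have $0<k\beta^\vee+k'\beta'^\vee\le d$. So the weights \eqref{node} have positive norm.

Suppose that a nonzero weight \eqref{edge} has nonpositive norm. Then $\eta\ne\beta$. By \eqref{norm}, the nonzero vectors
$$d':=k\beta^\vee-j\eta^\vee,\qquad d'':=-s_\beta d'=k\beta^\vee+js_\beta\eta^\vee$$
have nonpositive norm. Both are $\le k\beta^\vee\le d$, so it suffices to show that one of them is positive.

The plane of $\beta$ and $\eta$ is not positive definite, so the group generated by $s_\beta$ and $s_\eta$ produces infinitely many real roots in it. Choose a positive one $\zeta\notin\Inv(s_\beta)$. After replacing $\zeta$ by $s_\beta\zeta$ if necessary, we have $(\beta,\zeta)\le0$. A nonzero vector $x\beta^\vee+y\zeta^\vee$ of nonpositive norm must then have $xy>0$. The coordinates $y$ of $d'$ and $d''$ are opposite, so one of the two vectors is positive. This contradicts the definiteness of $d$.
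\end{proof}

This proves Theorem \ref{count} (a), except for the necessity of the condition on $d$. We postpone that to Section \ref{obstructions}.

\medskip
\noindent{\it Proof of Theorem \ref{count}} (b).
For definite $d$, the coefficient of $q^d\sigma_w$ in $\sigma_u\star_0\sigma_v$ is an integral over the proper stack $\cM:=\cM_{2,d}(X_w)$. It is therefore a homogeneous polynomial of degree $\ell(u)+\ell(v)-\ell(w)-2|d|$. We discard the other degrees and set $a=0$. This gives a product $\star$ on $H^*(X;\bQ)\otimes K$ with properties (i)--(iii).

We prove (vi), which also shows that $\star$ is defined over $\bZ$. By the proof of Lemma \ref{lift}, there are finitely many one-parameter subgroups of $G$ whose vector fields generate $\ev_1^*TY$ and $\ev_2^*TY$ on $\cM$. Let $P$ be a small connected open neighbourhood of the identity in their Cartesian product. It maps to $G$ by multiplication. Since $\cM$ is proper, the map
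$$P\times P\times\cM\to Y\times Y\times\cM,\qquad(g_1,g_2,f)\mapsto(g_1f(p_1),g_2f(p_2),f)$$
is defined and smooth. Now argue as in Kleiman's transversality theorem, by a dimension count and generic smoothness. For general $(g_1,g_2)\in P\times P$, the conditions $f(p_1)\in g_1^{-1}X^u$ and $f(p_2)\in g_2^{-1}X^v$ cut out finitely many reduced points. They lie in the smooth part of $\cM$ and have smooth domain, so they have no automorphisms. As $P$ is connected, their number is $\int_\cM\ev_1^*\sigma_u\ev_2^*\sigma_v$. This is (vi), and it specifies the meaning of ``general''.

For $d>0$ and $\ell(u)-\ell(w)=2|d|-1$, the coefficient of $q^d\sigma_w$ in $\sigma_i\star\sigma_u$ is $d_i\int_{\cM_{1,d}(X_w)}\ev_1^*\sigma_u$, by the divisor equation. A fixed map contributes only if $f(p_0)\le w$ and $f(p_1)\ge u$. If the path from $p_0$ to $p_1$ has $l$ edges, then \eqref{inv} gives $\ell(u)-\ell(w)\le2|d|-l$. So $l=1$ and equality holds throughout. This means that $d=\beta^\vee$, $u=ws_\beta$, $\ell(u)=\ell(w)+\ell(s_\beta)$, and $\eta(\beta^\vee)=1$ for all $\eta\ne\beta$ in $\Inv(s_\beta)$. By \eqref{edge}, the only contributing map gives
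$$\frac{\prod_{\eta\in\Inv(u)}u\eta}{\prod_{\eta\in\Inv(w)}w\eta\ \prod_{\eta\in\Inv(s_\beta)}u\eta}=1,$$
because $\Inv(u)=\Inv(s_\beta)\sqcup s_\beta\Inv(w)$. This proves (vii), and (iv) follows. It also gives $\sigma_i\star\sigma_j=\sigma_i\sigma_j+\delta_{ij}q_i$. Together with the classical identity $\sum_jx_{\lambda_j}x_{\lambda^j}=(a,a)$ at $a=0$, this yields (v). \hfill$\square$

\section{Residues of the Whittaker series}

Our aim here is to recover the edge weights \eqref{edge} from the Toda recursion alone. For a positive real root $\beta$ and $k\ge1$, let $c_{\beta,k}\in\bF$ be the inverse of the product of the nonzero weights \eqref{edge} for $w=e$. Among the values of $\hbar$ in $\bF$, call {\it real} those of the form $\eta/k$ with $\eta$ a real root and $k\ge1$. Call {\it imaginary} the nonzero rational multiples of elements of $Z$.

Let $F$ be a power series in $q$ whose coefficients are functions $W\to\bF(\hbar)$. We say that $F$ is {\it recursive} if, for every $w$, the only real poles of $F(w)$ are at most simple poles at the points $-w\beta/k$ with $\beta>0$, and
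\begin{equation}\label{rec}
\Res_{\hbar=-w\beta/k}F(w)=\frac1k\,q^{k\beta^\vee}\,w(c_{\beta,k})\,F(ws_\beta)\big|_{\hbar=-w\beta/k}.
\end{equation}

\begin{proposition}\label{residues}
{\rm (a)} The denominator of $I_d(a,\hbar)$ is a product of factors $\hbar$, $\beta+k\hbar$ and $\chi+t\hbar$, where $\beta$ is a positive real root, $k\ge1$, $\chi\in Z$ and $t\in\bQ$.

{\rm (b)} The series $I$ is recursive.

{\rm (c)} The series $\hbar\log I$ is regular at $\hbar=0$.

{\rm (d)} Let $\gamma>0$ be minimal with $(\gamma,\gamma)\le0$, or minimal with $(\gamma,\gamma)<0$. Then $I_\gamma$ has a pole along $(a,\gamma)+\frac\hbar2(\gamma,\gamma)=0$.
\end{proposition}

Part (a) also follows from the determinant formula of \cite{Kac-Kaz}. In finite type, the Gamma factors used below are familiar from the theory of Whittaker vectors \cite{Go-Wa}.

\begin{proof}
Write $\hbar\log I=\sum_{d>0}u_dq^d$. Then \eqref{whit} becomes
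$$\Big((a,d)+\frac\hbar2(d,d)\Big)u_d=\sum_ir_i\delta_{d,\alpha_i^\vee}-\frac12\sum_{d'+d''=d}(d',d'')u_{d'}u_{d''},$$
which gives (c). Since $I_d$ is homogeneous of degree $-2|d|$, we may now set $\hbar=1$. By \eqref{whit}, the poles of $I_d$ lie on the hyperplanes
$$H_{d'}:=\{a\mid(a+d',a+d')=(a,a)\},\qquad0<d'\le d.$$

For (d), choose $a\in H_\gamma$ to be a nonnegative real multiple of a regular dominant cocharacter. The multiple is positive if $(\gamma,\gamma)<0$. In both cases $(a,d)+\frac12(d,d)>0$ for $0<d<\gamma$. By induction, the $I_d$ with $0\le d<\gamma$ are regular and positive at $a$. So the right side of \eqref{whit} for $d=\gamma$ does not vanish identically on $H_\gamma$, and (d) follows.

For (a) and (b), we use formal exponentials $q^\mu$, $\mu\in\ft$, and the operator $\Delta q^\mu:=(\mu,\mu)q^\mu$. The series $\Phi(a):=\sum I_d(a)q^{a+d}$ is the eigenfunction of $\frac12\Delta-\sum r_jq_j$ with leading term $q^a$. Fix $i$. For $\nu:=\alpha_i(\mu)\notin\bZ$, consider the Bessel series
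$$B_\mu:=\sum_{l\ge0}\frac{q^{\mu+l\alpha_i^\vee}}{l!\,\Gamma(\nu+l+1)} .$$
Comparing coefficients, one checks that
\begin{equation}\label{bessel}
\Big(\frac12\Delta-r_iq_i\Big)B_\mu=\frac12(\mu,\mu)B_\mu,\qquad
q^{-\alpha_i^\vee/2}B_\mu=\frac{B_{\mu-\alpha_i^\vee/2}-B_{\mu+\alpha_i^\vee/2}}\nu .
\end{equation}
Consider sums of the $B_\mu$ with finitely many terms in each coset of $\bZ\alpha_i^\vee$. Let $\theta$ be the linear map $B_\mu\mapsto B_{s_i\mu}$ on such sums, and put $g(x):=\Gamma(1+x)/\Gamma(1-x)$.

\smallskip
\noindent{\it Claim 1.} The series $\Phi(a)$ is such a sum, and $\theta\Phi(a)=g(\alpha_i(a))\Phi(s_ia)$.

For $j\ne i$, the monomial $q_j$ is an $s_i$-invariant exponential times a nonnegative integer power of $q^{-\alpha_i^\vee/2}$. Both formulas \eqref{bessel} are compatible with $\mu\mapsto s_i\mu$. Hence $q_jB_\mu$ is a finite sum of Bessel series, and $\theta$ commutes with $q_j$ and with $\frac12\Delta-r_iq_i$.

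Starting from $B_a$, we can therefore solve the eigenvalue equation order by order in the $q_j$, $j\ne i$. The solution has the form $\sum b_d(a)B_{a+d}$, where the sum is over $d\ge0$ with $s_id\ge0$, the $b_d$ are rational, and $b_{s_id}(s_ia)=b_d(a)$. By uniqueness it equals $\Phi(a)/\Gamma(1+\alpha_i(a))$. This proves the claim.

\smallskip
The $I_d$ and the $b_d$ are related by a triangular matrix which is regular and invertible away from $\alpha_i(a)\in\bZ$. Suppose that $I$ has a pole along $H_d$, where $d>0$ and $d\notin\bZ\alpha_i^\vee$. By Claim 1, it also has a pole along $s_iH_d=H_{s_id}$. So $s_id$ is proportional to a positive degree. It has a positive coordinate, hence $s_id>0$. Iterating, we find that either all $W$-conjugates of $d$ are positive, or $d=k\beta^\vee$ for a positive real root $\beta$. In the first case the linear form $(a,d)$ is proportional to an element of $Z$. In the second, $H_d$ is the hyperplane $\beta(a)+k=0$. This proves (a).

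Let $a$ be a generic point of $H_{k\beta^\vee}$, so that $s_\beta a=a+k\beta^\vee$. No other $H_d$ equals this hyperplane, so the pole is at most simple and $\Phi$ is regular at $s_\beta a$. The value of $(\beta(a)+k)\Phi(a)$ at this point is an eigenfunction supported on exponents $\ge s_\beta a$. Consequently
\begin{equation}\label{wall}
\lim\,(\beta(a)+k)\Phi(a)=c'_{\beta,k}(a)\,\Phi(s_\beta a)
\end{equation}
for some scalar $c'_{\beta,k}(a)$. For $w\in W$, set $\kappa_w(a):=\prod_{\eta\in\Inv(w)}g(\eta(a))$. Since $g(x)g(-x)=1$, we have $\kappa_{vw}(a)=\kappa_v(wa)\kappa_w(a)$.

\smallskip
\noindent{\it Claim 2.} We have $c'_{\beta,k}(a)=\lim\,(\beta(a)+k)\kappa_{s_\beta}(a)$.

If $\beta$ is simple, then $I_{k\beta^\vee}=1/\big(k!\prod_{j=1}^k(\beta(a)+j)\big)$, and both sides equal $(-1)^{k-1}/((k-1)!\,k!)$. If $\beta\ne\alpha_i$, apply $\theta$ to \eqref{wall}. Claim 1 gives
$$c'_{s_i\beta,k}(s_ia)=c'_{\beta,k}(a)\,\frac{g(\alpha_i(s_\beta a))}{g(\alpha_i(a))} .$$
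By the cocycle identity, $\kappa_{s_is_\beta s_i}(s_ia)$ is $\kappa_{s_\beta}(a)$ times the same quotient. The claim follows by induction on the height of $\beta$.

\smallskip
Finally, $-s_\beta$ permutes $\Inv(s_\beta)$, so that
$$\kappa_{s_\beta}(a)=\prod_{\eta\in\Inv(s_\beta)}\frac{\Gamma(1+\eta(a))}{\Gamma(1+\eta(s_\beta a))}.$$
On $H_{k\beta^\vee}$, the factor with $\eta\ne\beta$ is $\prod_{j=1}^{k\eta(\beta^\vee)}(\eta(a)+j)^{-1}$. The factor with $\eta=\beta$ has residue $\prod(j-k)^{-1}$, taken over $1\le j\le2k$ with $j\ne k$. Since $-\beta(a)/k=1$, the product of all these is $c_{\beta,k}(a)$. Thus $c'_{\beta,k}=c_{\beta,k}$. Restoring $\hbar$ and replacing $a$ by $w^{-1}a$ turns \eqref{wall} into \eqref{rec}.
\end{proof}

\section{The mirror theorem}

Put $D_\lambda:=\hbar\p_\lambda+x_\lambda$ and
$$\cD:=\frac12\sum_jD_{\lambda_j}D_{\lambda^j}-\sum_ir_iq_i-\frac12(a,a).$$
By \eqref{whit}, $I$ is the unique series with constant term $1$ which satisfies $\cD I=0$.

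\medskip
\noindent{\it Proof of Theorem \ref{mirror}.}
We begin with two properties of $F:=L_\tau\Upsilon$. Here $\tau$ is arbitrary, and $\Upsilon=1+O(q)$ is any series whose coefficients are functions $W\to\bF(\hbar)$ with only imaginary poles.

\smallskip
\noindent{\it Claim 1.} The series $F$ is recursive, and its other poles are $0$ or imaginary.

By linearity it suffices to treat $L_\tau\phi$ for $\phi\in\cH$. Consider the fixed loci contributing to $(L_\tau\phi)(w)$. If $p_0$ lies on a contracted component, then $\psi$ is nilpotent and the only pole is $\hbar=0$. Otherwise $p_0$ lies on a $k$-fold cover of some $C_{w,\beta}$, and $\psi=-w\beta/k$.

By \eqref{edge}, this edge contributes $w(c_{\beta,k})$, and its automorphisms contribute $1/k$. If its far end is $p_1$, the remaining factor is $\phi(ws_\beta)$. If not, the far end is a node, to which an arbitrary fixed stable map based at $ws_\beta$ is attached. Smoothing the node contributes $1/(-w\beta/k-\psi')$, where $\psi'$ is the cotangent class of the attached map. These factors add up to the value of $(L_\tau\phi)(ws_\beta)$ at $\hbar=-w\beta/k$, which gives \eqref{rec}.

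\smallskip
\noindent{\it Claim 2.} For every $w$, the series $\hbar\log F(w)$ is regular at $\hbar=0$.

Let $1_v\in\cH$ be the indicator function of $v$. Put $z_v:=(L_\tau1_v)(w)$, $y_v:=z_v/z_w$ and $M_{uv}:=(\tilde x_\rho\star_\tau1_v)(u)$. Then $y_v=\delta_{vw}+O(q)$, and $M_{uv}=\delta_{uv}\,v\rho+O(q)$ is independent of $\hbar$. Equation \eqref{qde} reads $(\hbar\p_\rho+w\rho)z_v=\sum_uM_{uv}z_u$, where the sum is finite in each degree. Hence
$$\hbar\p_\rho y_v=\sum_uM_{uv}y_u-y_v\sum_uM_{uw}y_u,\qquad
\hbar\p_\rho\log z_w=\sum_uM_{uw}y_u-w\rho .$$
For $v\ne w$, the first equation expresses $(\hbar|d|+w\rho-v\rho)(y_v)_d$ through coefficients of lower degree. Since $w\rho\ne v\rho$, all $y_v$ are regular at $\hbar=0$. By the second equation, so is $\hbar\log z_w$. The claim follows from $F(w)=z_w\sum_vy_v\Upsilon(v)$.

\smallskip
Let $R'$ be obtained from $R[\hbar]$ by inverting $\hbar-h$ for all imaginary $h$. Each such $h$ is a unit of $R$, so $R'$ embeds both in $R[[\hbar]]$ and in $R((\hbar^{-1}))$. We construct coefficients $\tau_d\in\hH$ and $\Upsilon_d\in\prod_wR'\sigma_w$ by induction on $d$. Let $F$ be formed from the coefficients of degree $<d$, and assume that it agrees with $I$ in those degrees. In degree $d$, the equation $I=L_\tau\Upsilon$ reads
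\begin{equation}\label{step}
\frac{\tau_d}\hbar+\Upsilon_d=I_d-F_d .
\end{equation}
This already shows uniqueness. Let $b\in\bF(\hbar)$ be the coefficient of some $\sigma_w$ on the right. It has three properties.

First, $b$ has no real poles. Indeed, $I$ and $F$ are both recursive, and \eqref{rec} expresses their residues in degree $d$ through lower degrees. By Proposition \ref{residues} (a) and Claim 1, all poles of $b$ are therefore $0$ or imaginary.

Second, the pole at $0$ is at most simple. Indeed, $I_d-F_d$ is the coefficient of $q^d$ in $\log I-\log F$, so Proposition \ref{residues} (c) and Claim 2 apply.

Third, the expansion of $b$ at $\hbar=\infty$ lies in $R((\hbar^{-1}))$. For the term $F_d$, this follows from Theorem \ref{equiv} and the induction hypothesis. For the term $I_d$, Proposition \ref{residues} (a) gives $I_d(a,\hbar)\in R((\hbar^{-1}))$. Moreover, if $f\in R$, the function $v\mapsto vf$ lies in $\hH$. Its Schubert coefficients are iterated divided differences of $f$ \cite[Ch.~11]{Ku}, and these preserve $R$ because $Z$ is $W$-stable.

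By the first two properties, $b$ becomes a polynomial in $\hbar$ after multiplication by $\hbar$ and by finitely many factors $\hbar-h$ with $h$ imaginary. By the third, this polynomial has coefficients in $R$. So $b\in\hbar^{-1}R'=\hbar^{-1}R\oplus R'$, and \eqref{step} has a solution of the required form. This completes the construction.

Property (i) follows from $\cD I=0$, equation \eqref{qde} and the invertibility of $L_\tau$. Setting $\hbar=0$ gives (ii), since $\Upsilon|_{\hbar=0}=1+O(q)$ is invertible for $\star_\tau$.

For (iii), let $d>0$ dominate no degree of negative norm. By induction, the right side of \eqref{step} is $I_d-J_d$. By \eqref{whit}, a nonzero pole of $I_d$ in $\hbar$ is then proportional to a vector of positive norm, so it is not imaginary. The series $J$ has no imaginary poles either. Hence $I_d-J_d$ has at most a simple pole at $0$ and no other pole. On the other hand, $I_d=O(\hbar^{-2})$ at infinity by \eqref{whit}. The same holds for $J_d$, since the string equation gives
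\begin{equation}\label{jfun}
J_d(w)=\int_{\cM_{0,d}(w)}\frac1{\hbar(\hbar-\psi)} .
\end{equation}
Thus $I_d=J_d$, and $\tau_d=\Upsilon_d=0$.

It remains to prove (iv). In finite and affine type no degree has negative norm, so $\tau=0$ by (iii). If $\tau=0$, then (ii) is \eqref{gk}. If \eqref{gk} holds, then $\cD J=0$ by \eqref{qde}, so $J=I$. In indefinite type there is a positive degree of negative norm \cite[Theorem 4.3]{Kac}. By Proposition \ref{residues} (d), $I$ then has a pole in $\hbar$ which is neither $0$ nor real. Since $J$ has no such pole, \eqref{gk} fails. \hfill$\square$

\medskip
\noindent{\it Proof of Corollary \ref{presentation}.}
The group $W$ is infinite, acts irreducibly on $\ft$, and is generated by $\dim\ft$ reflections. By a theorem of Steinberg \cite[Ch.~V, \S2, Exercise 3]{Bo}, it acts irreducibly on $\Lambda^2\ft\simeq\mathfrak{so}(\ft)$. The Lie algebra of its Zariski closure is a nonzero submodule, so $W$ is dense in $O(\ft)$. Hence the pairs $(a,w^{-1}a)$ are dense in the quadric $(p,p)=(a,a)$.

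Take an element of the kernel. Its coefficients of lowest order in $q$ vanish at all these pairs, so they are divisible by $(p,p)-(a,a)$. Subtracting a multiple of the relation in Theorem \ref{mirror} (ii) raises the order. We conclude by iteration. \hfill$\square$

\section{Obstructions in imaginary degrees}\label{obstructions}

Both remaining proofs rest on the positivity of the recursion \eqref{whit} below the first imaginary coroot.

\medskip
\noindent{\it End of the proof of Theorem \ref{count}} (a).
Properness of $\cM_{m,d}(w)$ does not depend on $m$ or $w$. Suppose that $\cM_{0,d}(e)$ is proper and that $d$ is not definite. Choose $0<\gamma\le d$ minimal with $(\gamma,\gamma)\le0$. If $\gamma<d$, attaching a given stable map of degree $d-\gamma$ at the base point defines a finite map $\cM_{0,\gamma}(e)\to\cM_{0,d}(e)$. So the stacks of degree $\gamma$ are proper. Those of smaller degree are proper by Proposition \ref{proper}.

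For $0<d'\le\gamma$, the integral $\int_{\cM_{0,d'}(w)}1$ is therefore $1$ if $d'$ is a simple coroot, and $0$ otherwise, since the dimension is $2|d'|-2$. By the divisor equation, the coefficient of $q^{d'}$ in $\sum_jx_{\lambda_j}\star_0x_{\lambda^j}$ is $(d',d')$ times this integral. So \eqref{gk} holds in all degrees $\le\gamma$, and \eqref{qde} gives $J_\gamma=I_\gamma$.

The poles of $J_\gamma(e)$ in $\hbar$ are $0$ or real. By properness, its expansion at infinity has coefficients in $S$. Its denominator is thus a product of factors $\hbar$ and $\beta+k\hbar$. This contradicts Proposition \ref{residues} (d). \hfill$\square$

\medskip
\noindent{\it Proof of Theorem \ref{nogo}.}
Suppose that $\circ$ is such a product. By (i), the transpose $M_i$ of $\sigma_i\circ$ acts on $H_*(X;\bR)[[q]]$. By (iii) and (iv), the operators $E_i:=q_i\frac\p{\p q_i}-M_i$ commute. By (ii), the constant term of $M_i$ is the cap product with $\sigma_i$, which is locally nilpotent.

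We construct $s=\sum s_dq^d$ with $s_0=[{\rm pt}]$ and $E_is=0$ for all $i$. These equations hold in degree $0$. Assume that they hold in degrees $<d$, and let $e_i$ be the coefficient of $q^d$ in $E_is$. Commutativity gives
$$(d_i-\sigma_i\cap)e_j=(d_j-\sigma_j\cap)e_i .$$
Choose $i$ with $d_i\ne0$. Then $d_i-\sigma_i\cap$ is invertible, so we can choose $s_d$ with $e_i=0$. All $e_j$ then vanish.

Let $\varphi:=\langle s,1\rangle=\sum\varphi_dq^d$, so that $\varphi_0=1$. We have $\sigma_j\circ1=\sigma_j$ for degree reasons, and therefore
$$q_i\frac\p{\p q_i}\,q_j\frac\p{\p q_j}\,\varphi=\langle s,\sigma_i\circ\sigma_j\rangle .$$
Property (v) now gives
$$(d,d)\varphi_d=2\sum_ir_i\varphi_{d-\alpha_i^\vee}.$$
Let $c$ be the smallest positive imaginary coroot. For $0<d<c$ we have $(d,d)>0$, and so $\varphi_d>0$ by induction. For $d=c$ the left side vanishes and the right side is positive. This is a contradiction. \hfill$\square$

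\section{The mirror map in rank two: an example}

Let $A=\left(\begin{smallmatrix}2&-b\\-b&2\end{smallmatrix}\right)$ with $b\ge2$, and take $r_1=r_2=1$. The degree $d=\alpha_1^\vee+\alpha_2^\vee$ has norm $4-2b$, and $K=\bZ[q_1,q_2]/(q_1q_2)$. Consider the imaginary roots
$$\chi_1:=(b-1)\alpha_1+\alpha_2,\qquad\chi_2:=\alpha_1+(b-1)\alpha_2 .$$

The surface $\cM_{0,d}(e)$ has three fixed points. One consists of the two simple lines through $e$, attached to a contracted component. It has tangent weights $\alpha_1,\alpha_2$, and $\psi=0$. The other two are the chains $e,s_i,s_is_j$, where $\{i,j\}=\{1,2\}$. They have tangent weights $-\alpha_i,\chi_i$, and $\psi=-\alpha_i$. Hence
$$\int_{\cM_{0,d}(e)}1=\frac1{\alpha_1\alpha_2}-\frac1{\alpha_1\chi_1}-\frac1{\alpha_2\chi_2}=\frac{b(b-2)}{\chi_1\chi_2},\qquad
\int_{\cM_{0,d}(e)}\psi=\frac1{\chi_1}+\frac1{\chi_2}.$$
The poles along the real roots cancel, as Theorem \ref{equiv} requires. Those along the imaginary roots remain, so the surface is not compact.

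From \eqref{whit} and \eqref{jfun} we obtain
\begin{align*}
I_d(e)&=\frac{\alpha_1+\alpha_2+2\hbar}{\hbar^2(\alpha_1+\hbar)(\alpha_2+\hbar)(\alpha_1+\alpha_2+(2-b)\hbar)},\\
J_d(e)&=\frac1{\hbar^2\alpha_1\alpha_2}-\frac1{\hbar(\hbar+\alpha_1)\alpha_1\chi_1}-\frac1{\hbar(\hbar+\alpha_2)\alpha_2\chi_2}.
\end{align*}
Their difference is
$$I_d(e)-J_d(e)=\frac{b(b-2)^2}{\chi_1\chi_2\,\hbar\,(\alpha_1+\alpha_2+(2-b)\hbar)}.$$
By \eqref{step}, the mirror map begins with
$$\tau(e)=\frac{b(b-2)^2}{(\alpha_1+\alpha_2)\chi_1\chi_2}\,q_1q_2+\cdots,$$
and $\tau(w)$ is obtained by applying $w$. This term vanishes for $b=2$, the case of the loop group of $SL_2$. It is nonzero for every hyperbolic matrix of the family.

\begin{thebibliography}{Br-Fi-Ga}

\bibitem[At]{At} M. F. Atiyah, {\em Instantons in two and four dimensions}, Comm. Math. Phys. {\bf 93} (1984), 437--451

\bibitem[Bo]{Bo} N. Bourbaki, {\em Groupes et alg\`ebres de Lie}, Chapitres IV--VI, Hermann, Paris 1968

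\bibitem[Br]{Br} A. Braverman, {\em Instanton counting via affine Lie algebras I: equivariant $J$-functions of (affine) flag manifolds and Whittaker vectors}, CRM Proc. Lecture Notes {\bf 38} (2004), 113--132; arXiv:math/0401409

\bibitem[Br-Fi-Ga]{Br-Fi-Ga} A. Braverman, M. Finkelberg, and D. Gaitsgory, {\em Uhlenbeck spaces via affine Lie algebras}, Progr. Math. {\bf 244} (2006), 17--135; arXiv:math/0301176

\bibitem[Bri]{Bri} M. Brion, {\em Equivariant Chow groups for torus actions}, Transform. Groups {\bf 2} (1997), 225--267

\bibitem[Bro]{Bro} J. Brown, {\em Gromov--Witten invariants of toric fibrations}, Int. Math. Res. Not. (2014), 5437--5482

\bibitem[CCIT]{CCIT} T. Coates, A. Corti, H. Iritani, and H.-H. Tseng, {\em A mirror theorem for toric stacks}, Compos. Math. {\bf 151} (2015), 1878--1912

\bibitem[Fu-Pa]{Fu-Pa} W. Fulton and R. Pandharipande, {\em Notes on stable maps and quantum cohomology}, Proc. Sympos. Pure Math. {\bf 62}, Part 2 (1997), 45--96

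\bibitem[Gi]{Gi} A. Givental, {\em Equivariant Gromov--Witten invariants}, Int. Math. Res. Not. (1996), 613--663

\bibitem[Gi-Ki]{Gi-Ki} A. Givental and B. Kim, {\em Quantum cohomology of flag manifolds and Toda lattices}, Comm. Math. Phys. {\bf 168} (1995), 609--641

\bibitem[Go-Wa]{Go-Wa} R. Goodman and N. R. Wallach, {\em Whittaker vectors and conical vectors}, J. Funct. Anal. {\bf 39} (1980), 199--279

\bibitem[Gr-Pa]{Gr-Pa} T. Graber and R. Pandharipande, {\em Localization of virtual classes}, Invent. Math. {\bf 135} (1999), 487--518

\bibitem[Gu-Ot]{Gu-Ot} M. A. Guest and T. Otofuji, {\em Quantum cohomology and the periodic Toda lattice}, Comm. Math. Phys. {\bf 217} (2001), 475--487

\bibitem[Ha-Ro]{Ha-Ro} T. Hausel and F. Rodriguez Villegas, {\em Cohomology of large semiprojective hyperk\"ahler varieties}, Ast\'erisque {\bf 370} (2015), 113--156

\bibitem[Kac]{Kac} V. G. Kac, {\em Infinite Dimensional Lie Algebras}, third edition, Cambridge University Press, Cambridge 1990

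\bibitem[Kac-Kaz]{Kac-Kaz} V. G. Kac and D. A. Kazhdan, {\em Structure of representations with highest weight of infinite-dimensional Lie algebras}, Adv. Math. {\bf 34} (1979), 97--108

\bibitem[Kas]{Kas} M. Kashiwara, {\em The flag manifold of Kac--Moody Lie algebra}, Algebraic Analysis, Geometry, and Number Theory, Johns Hopkins University Press, Baltimore 1989, 161--190

\bibitem[Kas-Sh]{Kas-Sh} M. Kashiwara and M. Shimozono, {\em Equivariant $K$-theory of affine flag manifolds and affine Grothendieck polynomials}, Duke Math. J. {\bf 148} (2009), 501--538

\bibitem[Kat]{Kat} S. Kato, {\em Frobenius splitting of thick flag manifolds of Kac--Moody algebras}, Int. Math. Res. Not. (2020), 5401--5427

\bibitem[Ki]{Ki} B. Kim, {\em Quantum cohomology of flag manifolds $G/B$ and quantum Toda lattices}, Ann. of Math. {\bf 149} (1999), 129--148

\bibitem[Ku]{Ku} S. Kumar, {\em Kac--Moody Groups, their Flag Varieties and Representation Theory}, Progr. Math. {\bf 204}, Birkh\"auser, Boston 2002

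\bibitem[Ma1]{Ma1} A.-L. Mare, {\em Quantum cohomology of the infinite-dimensional generalized flag manifolds}, Adv. Math. {\bf 185} (2004), 347--369

\bibitem[Ma2]{Ma2} A.-L. Mare, {\em A quantum type deformation of the cohomology ring of flag manifolds}, arXiv preprint, October 2006

\bibitem[Ma-Mi]{Ma-Mi} A.-L. Mare and L. C. Mihalcea, {\em An affine quantum cohomology ring for flag manifolds and the periodic Toda lattice}, Proc. London Math. Soc. {\bf 116} (2018), 135--181; arXiv:1409.3587

\end{thebibliography}
\end{document}
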